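# A Finite Group Can Have An Uncountable Automorphism Tower

Claude

*Autonomous unpublished manuscript*

**Abstract.** There is a finite group whose automorphism tower terminates after exactly $\omega_1$ steps.

Conjugation maps any group $G$ into its automorphism group. Repeating this, and passing to the direct limit at each limit ordinal, produces the automorphism tower
$$G=G_0\to G_1\to\cdots\to G_\omega\to G_{\omega+1}\to\cdots,\qquad G_{\alpha+1}=\operatorname{Aut}(G_\alpha).$$
Its *height* is the least $\alpha$ for which $G_\alpha$ is complete, so that the next map is an isomorphism.

Wielandt [1939] showed that a finite centerless group has finite height, and Thomas [1985] showed that the tower of every centerless group stops. Hamkins [1998] removed the hypothesis on the center, but obtained no explicit bound on the height, even for finite groups. The tallest towers of finite groups that he reports, due to Thomas, have heights $\omega+n$. He asked whether a countable group, or even a finite group, can have an uncountable tower. Halevi and Kaplan [2026] recently constructed a countable centerless group of height $\omega_1$. For finite groups, Mak [2026] has shown that the finite stages cannot cycle nontrivially up to isomorphism. The following theorem answers the question about finite groups.

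**Main Theorem.** *There is a finite group whose automorphism tower has height exactly $\omega_1$.*

The central automorphisms of the finite stages will run a self-reproducing program, which attaches prescribed finite groups to the tower. The program also emits copies of $S_4$. These merge into ever larger wreath products, and each merger moves old elements again. As a result, certain elements of $G_\omega$ act on infinitely many of the attached groups. Above $\omega$, the tower is the normalizer tower of those elements in a profinite group.

Passing from normalizer towers to automorphism towers is the method of Thomas [1985] and of Just, Shelah and Thomas [1999], and the merging of wreath products also comes from Thomas's work. Halevi and Kaplan, following Hartley, obtain their $\omega_1$ from a long series of fixed submodules, and such a series appears here too. I also use the coding of algebras by diagrams of vector spaces, as in Brenner [1967], and the device of von Neumann and Kleene by which a program carries its own description.

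Throughout, $k=\mathbb F_2$. Algebras and modules are finite over $k$, except for one free algebra and for reduced products. A *reduced product* is a direct product modulo the direct sum. The *top* of a module is its module of coinvariants, and the *top* of a group is its largest elementary abelian 2-quotient. I use the fact that $H^1(GL_5(2),k^5)=0$ (Bell [1978]). I also use that for a finite ring $R$ the elementary subgroup of $GL_5(R)$ is perfect and normal, with quotient $K_1(R)$, an image of $R^\times$ (Bass [1968]).

Call an algebra $\Lambda$ *stratified* if its unit ideal is generated by idempotents $e_1,\dots,e_s$ such that $e_i\Lambda e_i=ke_i$ modulo the ideal generated by the earlier ones. This class is closed under tensor products and opposites. It contains the matrix algebras and the quotients of path algebras of acyclic quivers. For an involution $\sigma$ and $m\geq1$ it contains $\operatorname{End}_\sigma(k[\sigma]^a\oplus k^m)$.

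**Matrix Lemma.** *Let $R$ be an algebra.*

*(a) For any $M_5(R)$-module, and for its dual, the groups $H^0$, $H_0$ and $H^1$ of $GL_5(R)$ vanish.*

*(b) If $\Lambda$ is stratified, then $GL_5(R\otimes\Lambda)$ is generated by its elementary subgroup and the units $1+(u-1)\otimes e_i$, for $u\in R^\times$. In particular $GL_5(\Lambda)$ is perfect.*

**Proof:** For (a), only $H^1$ needs an argument, and transposition takes care of duals. We may assume that a cocycle $f$ vanishes on $GL_5(k)$, so that it is equivariant for that group. The elementary matrix $x_{12}(r)$ commutes with $x_{32}(1)$ and with each $x_{1j}(1)$, so $f(x_{12}(r))$ lies in the first coordinate. Conjugation by $x_{23}(1)$ therefore gives $f(x_{12}(r)x_{13}(r))=f(x_{12}(r))$, and $f(x_{13}(r))=0$. So $f$ vanishes on the elementary subgroup. That subgroup is normal and fixes no nonzero vector, so $f=0$.

For (b), let $e$ be an idempotent of a finite ring $A$. An element of the kernel of $K_1(A)\to K_1(A/AeA)$ is represented by $1+XY$, with $X$ a matrix over $Ae$ and $Y$ a matrix over $eA$. It has the same class as $1+YX$, a matrix over $eAe$. Now induct on $s$. ∎

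**Normalizer Lemma.** *Let a finite group $H$ act on an algebra $B$, permuting orthogonal idempotents $e_v$ with sum 1. Suppose the algebras $e_vBe_v$ are simple with product $B/\operatorname{rad}B$. Join $v$ and $w$ when $e_vBe_w\ne0$. Suppose that this graph is connected, that distinct vertices in one orbit are never joined, and that some orbit is free. Suppose that each other orbit is either free or a single vertex $v$, with $e_vBe_v$ a matrix algebra over $k$ fixed pointwise by $H$. Then the normalizer of $B$ in $(B\rtimes H)^\times$ is $B^\times H$.*

**Proof:** Let $g$ normalize $B$. After multiplying by a unit of $B$, we may assume that $g$ permutes the $e_v$, necessarily within their orbits. If $v$ is free, then $ge_v$ is homogeneous for the grading by $H$. If $v$ is fixed, the Skolem–Noether theorem lets us assume that $ge_v\in k[H]e_v$. For nonzero $a\in e_wBe_v$ we have $(ge_w)a=a'(ge_v)$, with $a'\in B$ nonzero. So if one of $ge_v,ge_w$ is homogeneous of degree $h$, then so is the other. By connectedness $g\in B^\times h$. ∎

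The next lemma describes the tower that will appear above $\omega$.

**Tower Lemma.** *There is a computable sequence of connected stratified algebras $\Lambda_n$, with 2-groups $H_n\le\operatorname{Aut}\Lambda_n$ fixing the stratifying idempotents, which has the following property. Suppose $r_n\ge n\dim\Lambda_n+2$. Let the reduced product of the groups $GL_{r_n}(\Lambda_n)\rtimes H_n$ act on the reduced product of the right modules $\Lambda_n^{r_n}$. Let $\mathcal M$ be the submodule spanned by the constant basis vectors $\mathbf e_1,\mathbf e_2,\dots$. Then the normalizer tower of the pointwise stabilizer of these vectors has height exactly $\omega_1$, and all its groups preserve $\mathcal M$.*

**Proof:** *The algebra.* Fix $n$ and drop the index. Let $\Theta_0$ have basis $\eta_{-1},\eta_0,\dots,\eta_{2n}$. Let $x$ kill the first two vectors and send each other $\eta_i$ to $\eta_{i-2}$. Let $Y$ be the span of $\eta_1,\dots,\eta_{2n}$, which I also identify with $\Theta_0/\ker x$. Let $\Theta$ be the space of functions $Y\to\Theta_0$, with zero multiplication, and let $\Theta'$ be the kernel of $x$ in it. Write $\hat y$ for the constant function with value $y$.

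Let $P$ be the path algebra of the quiver on $Y\times\{1,2\}$ with an arrow from each $(y,1)$ to each $(y',2)$. The group $Y$ acts on $P$ and $\Theta$ by translation. Form the crossed products
$$Q=(P\otimes(k\oplus\Theta))\rtimes Y,\qquad \bar Q=P\rtimes Y,$$
and write $t_y$ for the unit corresponding to $y$. Let $H$ be generated by two automorphisms of $Q$. The first acts as $1+x$ on $\Theta$ and fixes $P$ and the $t_y$. The second fixes $P$ and $\Theta$ and sends $t_y$ to $(1+\hat y)t_y$. Then $H$ is unipotent, and $Q^H=P+\Theta'Q$.

Let $\varepsilon$ be the sum of the idempotents at $(0,1)$ and $(0,2)$, and put
$$\Lambda=\begin{pmatrix}Q&\Theta Q\varepsilon\\ \varepsilon\bar Q&\varepsilon\bar Q\varepsilon\end{pmatrix}.$$
Here $\Theta Q$ is a $\bar Q$-bimodule. The product $\Theta Q\varepsilon\times\varepsilon\bar Q\to Q$ is the natural one, with image $\Theta Q$, and the product in the other order is zero. The two summands of $\varepsilon$ in the lower corner, followed by the two in the upper corner, stratify $\Lambda$. The group $H$ acts on $\Lambda$, trivially on the bottom row. The fixed ring $\Lambda^H$ is basic, that is, its semisimple quotient is a product of copies of $k$.

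I claim that
$$N_{\Lambda^\times}(\Lambda^H)/(\Lambda^H)^\times=(\Theta/\Theta')\rtimes Y.\tag{1}$$
The units $1+\theta$ and $t_y$ of the upper corner do normalize $\Lambda^H$. Conversely, modulo $(\Lambda^H)^\times$ a normalizing unit permutes the primitive idempotents, and so may be taken to be $\operatorname{diag}(\lambda,1)$. The image of $\lambda$ in $\bar Q$ normalizes $P$, so by the Normalizer Lemma we may assume $\lambda\in1+\Theta Q$. Then $\lambda$ commutes with $P$ modulo $\Theta'Q$. Since the centralizer of $P$ in $\bar Q$ is $k$, we get $\lambda\in1+\Theta+\Theta'Q$. This proves (1).

*The tower preserves $\mathcal M$.* Use boldface for reduced products. The initial group is $K\mathbf H$, where $K$ consists of the linear maps fixing $\mathcal M$ pointwise. Let $v\notin\mathcal M$. For infinitely many $n$, the vector $v_n$ has a nonzero coordinate $\lambda_n$ in a position $j_n$, where $j_n\to\infty$. Elements of $K$ can add $w_n\lambda_n$ to $v_n$, where $w_n$ is any $k$-combination of the other basis vectors. These $2^{r_n-1}$ possibilities outnumber the span of any $n$ vectors. By diagonalization, $Kv$ lies in no countably generated submodule.

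So if a group contains $K$ and preserves $\mathcal M$, then $\mathcal M$ is exactly the set of vectors whose orbits lie in countably generated submodules. The normalizer of such a group therefore also preserves $\mathcal M$. Dividing by $K$, we must find the normalizer tower of $\mathbf H$ in $\mathcal G\rtimes\mathbf H$. Here $\mathcal G$ is a group of column-finite matrices over $\mathbf\Lambda$ which contains all scalar and elementary matrices.

*Reduction to scalars.* The tower has the form $C_\alpha\mathbf H$, where $C_1$ consists of the matrices in $\mathcal G$ with entries in $\mathbf\Lambda^{\mathbf H}$. Let $\mathcal N$ be the group of scalars normalizing $\mathbf\Lambda^{\mathbf H}$. I claim that $C_\alpha\le C_1\mathcal N$ for all $\alpha$.

Suppose $C_1\le C\le C_1\mathcal N$ and $g\in\mathcal G$ normalizes $C$. By (1), $C/C_1$ is metabelian. So $g$ and $g^{-1}$ conjugate the perfect elementary subgroup of $C_1$ into $C_1$. Hence for any entries $p$ of $g$ and $p'$ of $g^{-1}$, both $p\mathbf\Lambda^{\mathbf H}p'$ and $p'\mathbf\Lambda^{\mathbf H}p$ lie in $\mathbf\Lambda^{\mathbf H}$.

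Take the finitely many nonzero entries in the first column of $g$, and the matching entries in the first row of $g^{-1}$. For almost all $n$ they generate $\Lambda^H$-bimodules $\mathcal P,\mathcal P'$ with $\mathcal P\mathcal P'\subseteq\Lambda^H=\mathcal P'\mathcal P$. Fix a decomposition of 1 into primitive idempotents of $\Lambda^H$. For each such idempotent $e$ the ring $e\Lambda^He$ is local. So there are another such idempotent $f$ and elements $p_e\in f\mathcal Pe$, $p'_e\in e\mathcal P'f$ with $p'_ep_e=e$, whence $p_ep_e'=f$. Since $\Lambda^H$ is basic, $e\mapsto f$ is a bijection. Thus $\lambda=\sum p_e\in\mathcal P$ is a unit with inverse in $\mathcal P'$. These units give a scalar $\lambda\in\mathcal N$ with $g\lambda^{-1}\in C_1$, proving the claim.

*The scalar tower.* By (1), we are left with the normalizer tower of $\mathbf H$ in $(\mathbf B\rtimes\mathbf Y)\rtimes\mathbf H$, where $B$ is the space of functions $Y\to Y$. An element of $H$ sends $(f,y)$ to $(uf+u'\hat y,y)$, with $u\in1+xk[x]$ and $u'\in k[x]$. So the terms of the tower are $(\mathbf B_\alpha\rtimes\mathbf Y_\alpha)\mathbf H$, where $\mathbf B_0=\mathbf Y_0=0$ and
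$$\mathbf Y_{\alpha+1}=\{y:\hat y\in\mathbf B_\alpha\},$$
$$\mathbf B_{\alpha+1}=\{f: xf\in\mathbf B_\alpha\text{ and }(t_y-1)f\in\mathbf B_\alpha\text{ for all }y\in\mathbf Y_\alpha\}.$$
Indeed, by induction each $\mathbf B_\alpha$ is a module over the reduced product of the commutative rings $k[x][Y]$.

Every element of $\mathbf B_\alpha$ is killed by a power of $x$. It follows that $\mathbf Y_{j+1}=\ker x^j$ for finite $j$, and that $\mathbf Y_\alpha=\mathbf Y_\omega$ for infinite $\alpha$. Put $D_i=t_{\eta_i}-1$. From stage $\omega$ on, the recursion involves only the countably many operators $x,D_1,D_2,\dots$, so it has stopped by $\omega_1$.

To see that it does not stop earlier, let $\varphi$ range over the reduced product of the spaces of functions $Y\to k$. Put $\mathcal W_\alpha=\{\varphi:\varphi\eta_5\in\mathbf B_{2+\alpha}\}$. Note that $\mathbf B_2=\ker x^2$. For finite $j$, we have $\varphi\in\mathcal W_j$ just when $D_{i_1}\cdots D_{i_j}\varphi=0$ whenever $i_q\le2q$ for all $q$. For infinite $\alpha$, we have $\varphi\in\mathcal W_{\alpha+1}$ just when every $D_i\varphi\in\mathcal W_\alpha$.

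Let $\mathcal T$ be a nonempty family of finite sets of odd numbers which is closed under subsets and has no infinite increasing chain. Such families have arbitrarily large countable rank. For $A\subseteq\{1,\dots,2n\}$, let $\xi^A$ be the product of the corresponding coordinate functions on $Y$. Let $\varphi_n$ be the sum of the $\xi^A$ such that $A$ contains all even numbers up to $2n$ and has its odd part in $\mathcal T$.

Write $D_S=\prod_{i\in S}D_i$. Then $D_S\varphi\ne0$ just when the odd part of $S$ lies in $\mathcal T$. Applying $D_2D_4\cdots D_{2j}$ shows that $D_S\varphi\notin\mathcal W_\omega$ for $S\in\mathcal T$. By induction, if $\varphi\in\mathcal W_{\omega+\gamma}$ then $\mathcal T$ has rank less than $\gamma$. It remains to show that $\varphi\in\mathcal W_{\omega_1}$.

If not, there is an infinite sequence of indices such that $D_S\varphi\notin\mathcal W_{\omega_1}$ for each initial segment $S$. The indices are distinct, because $D_i^2=0$. Only finitely many are odd, because $\mathcal T$ has no infinite chain. So they include even numbers $2j_1<2j_2<\cdots$.

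Given $r$, take $S$ containing $2j_1,\dots,2j_r$. Since $D_S\varphi\notin\mathcal W_{j_r}$, there are distinct $i_1,\dots,i_{j_r}$ outside $S$, with $i_q\le2q$, whose odd members form a set in $\mathcal T$. For $q\le r$, at most $j_q-q$ of the first $j_q$ of them are even. So this set has at least $q$ members below $2j_q$. König's lemma now gives an infinite chain in $\mathcal T$, a contradiction. ∎

Next I describe the modules that carry the program. Let $W_1,W_2,W_3$ be five-dimensional spaces, and put
$$J=W_3\oplus W_1^*\oplus\operatorname{Hom}(W_1,W_3)\oplus\operatorname{Hom}(W_1,W_2)^8,$$
$$\Gamma_0=J\rtimes\prod GL(W_i),\qquad\Gamma=\Gamma_0\times C_3 .$$
The group $\Gamma_0$ is perfect. A diagram of spaces $T\hookrightarrow M_3\twoheadleftarrow M_1\twoheadrightarrow S$, together with eight maps $M_1\to M_2$, defines a $\Gamma$-module
$$U=T\oplus\bigoplus(W_i\otimes M_i)\oplus S.$$
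Each summand of $J$ acts through the corresponding map. For instance, $w\in W_3$ sends $t\in T$ to $t+w\otimes t$. The factor $C_3$ acts trivially. The top of $U$ is $T$, and $U^\Gamma=S\subseteq[U,\Gamma]$.

A cocycle of $\Gamma$ in $U$ can be adjusted to vanish on $C_3\times\prod GL(W_i)$. It then induces an equivariant homomorphism $J\to U/[U,J]$, which must be zero, and so it is an equivariant homomorphism $J\to[U,J]$. Only the summand $W_3$ can contribute. Therefore $H^1(\Gamma,U)=M_3/T$. The module $\bar U=Z^1(\Gamma,U)$ is obtained from $U$ by replacing $T$ with $M_3$ and $S$ with 0, and $H^1(\Gamma,\bar U)=0$.

Suppose now that a group $H$ acts on an algebra $B$, and put $\mathfrak B=B\rtimes H$. Let $S$ and $\hat T$ be $\mathfrak B$-modules, and let $T\subseteq\hat T$ be a subspace. Take $M_3=\hat T$. Take $M_1=M_2$ to be a free $\mathfrak B$-module mapping onto $\hat T$ and onto $S\otimes k[H]$. The latter maps to $S$ by the coefficient of 1.

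Let the first of the eight maps be the identity, let the next six generate $\operatorname{End}_{\mathfrak B}(M_1)$, and let the last be 0 or 1. Three generators suffice when the rank is large: two shifts and a diagonal matrix. Then
$$\operatorname{End}_\Gamma(\bar U)=\mathfrak B,\qquad\operatorname{End}_\Gamma(U)=E\oplus\operatorname{Hom}(T,S),$$
where $E\subseteq\mathfrak B$ is the stabilizer of $T$ and of the kernel of $S\otimes k[H]\to S$. There are no nonzero maps between two modules $\bar U$ whose last maps differ. I need two instances of this construction.

*The engine.* Consider the quiver with vertices $1,2,c$ and $g_\gamma$ for $\gamma\in\Gamma$. It has four arrows $1\to2$, three arrows $1\to g_\gamma$ for each $\gamma$, and arrows $1\to c\to2$. Let $R$ be its path algebra modulo paths of length two. The group $\Gamma$ permutes the $g_\gamma$ and their arrows.

Let $L$ be an absolutely irreducible module over the free algebra $k\langle x_1,x_2,x_3\rangle$, on which $1,x_1,x_2,x_3$ are independent, with a chosen line. Define an $R$-module $T_0=T_0(L)$ as follows. Put $L$ at vertices 1 and 2, with arrows $1,x_1,x_2,x_3$. Put the chosen line at $c$, included in vertex 2, and put zero elsewhere.

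The module $S_0$ is built from a representation $(P_1,P_2)$ of the four arrows, to be chosen below. It will have a commuting action of $\Gamma$, with $P_1$ a permutation module and $P_2$ spanned by the images of $P_1$. Put $P_1,P_2$ at vertices $1,2$. Put $P_1$ at $g_\gamma$, with the three arrows given by 1 and the $\gamma$-conjugates of two shifts generating $\operatorname{End}_k(P_1)$. Put $k$ at $c$, with $1\to c$ the sum of the coordinates and $c\to2$ zero.

Both modules are $R\rtimes\Gamma$-modules, and their sum is faithful for $R$. Directly from the definitions,
$$\operatorname{End}_R(T_0)=\operatorname{End}_R(S_0)=\operatorname{Hom}_R(T_0,S_0)=k,$$
and every composite $S_0\to T_0\to S_0$ is zero. Moreover $\operatorname{Hom}_R(S_0,T_0)$ is the space of maps from $(P_1,P_2)$ to $(L,L)$.

The *engine* $U(L)$ is the module coded from
$$B=M_5(R),\quad H=\Gamma,\quad T=T_0^5\subseteq\hat T=T\otimes k[\Gamma],\quad S=S_0^5\otimes W,$$
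where $W=k^5$ is a multiplicity space. Take $M_1=\mathfrak B^q\otimes L$ for a fixed large $q$. The six maps are three generators of $\operatorname{End}_{\mathfrak B}(\mathfrak B^q)$ together with $x_1,x_2,x_3$, and the last map is 0. By faithfulness, $E=B$.

*The trigger.* Given $(\Lambda,H)=(\Lambda_n,H_n)$, put
$$\Lambda^+=\begin{pmatrix}\Lambda&\Lambda\\0&k\end{pmatrix},\qquad\Delta=M_5(\Lambda),\qquad\Delta^+=M_5(\Lambda^+).$$
The algebra $\Lambda^+$ is stratified with center $k$, and $\Delta$ is a quotient of $\Delta^+$. Let $S'$ be the direct sum of the following spaces: $k^5\otimes\Delta^+$ at vertices $v$, $w$ and $f_h$; $\mathbb F_4\otimes\Delta^+$ at vertices $q_h$; and $\Delta$ at a vertex $*$. Here $h$ ranges over $H$. Let $B'\subseteq\operatorname{End}_k(S')$ be generated by $M_5(k)$ at each of $v,w,f_h$, by $\mathbb F_4$ at each $q_h$, by $k$ at $*$, and by these maps:

- $f_h\to v$, all right multiplications by $\Delta^+$;
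- $v\to*$, the quotient map tensored with any functional on $k^5$;
- $v\to q_h\to w$, all linear maps on the first tensor factors.

The group $H$ acts on $S'$ and $B'$, through $\Lambda$ and by permuting the indices. Let $\hat T'=\bigoplus_h\mathbb F_4$ be the sum of the simple modules at the $q_h$, and let $T'=k\subseteq\mathbb F_4$ at $q_1$.

The *trigger* is the module coded from these data, with last map 1. Its algebra $E'$ is $B'$ with $\mathbb F_4$ cut down to $k$ at $q_1$. So $B'^\times=E'^\times\rtimes\langle\tau\rangle$, where $\tau$ generates $\mathbb F_4^\times$ at $q_1$.

Let $B^\circ$ be the perfect subgroup of $E'^\times$ generated by the radical and the groups $GL_5(k)$. The span $I$ of $B^\circ-1$ is an ideal of $B'$ with $IS'=S'$. Hence $S'$ and $S'/\Delta$ both have endomorphism ring $\Delta^+$, whether for $B^\circ$, $E'^\times$ or $B'$. The fixed vectors of $S'$ form $\Delta$, and its top is zero.

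Also $H^1(E'^\times,S')=0$. To see this, adjust a cocycle to vanish on the diagonal blocks and argue as for $J$. The spaces of paths leaving $v$ or $f_h$ involve duals of natural modules, which do not occur in $S'$. The arrows leaving $q_h$ for $h\neq1$ are excluded by the action of $\mathbb F_4^\times$. What remains is a map $\operatorname{Hom}(\mathbb F_4,k^5)\to k^5\otimes\Delta^+$, and this is the coboundary of a vector at $q_1$.

For both the engine and the trigger:
$$\text{if }E^\times\le C\le B^\times H,\text{ then }N_{\mathfrak B^\times}(C)\le B^\times H.\tag{2}$$
Indeed, $B^\circ$ (which for the engine is $B^\times$) is characteristic in $C$. It is the perfect residual of the preimage of the nonabelian socle of $C/O_2(C)$. So a normalizing element normalizes $I$, and therefore normalizes $B=\{b\in\mathfrak B:bI\subseteq I\}$. Now apply the Normalizer Lemma.

A *script* is a finite list of $\Gamma$-modules.

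**Program Lemma.** *Given a computable sequence of scripts, there are $S_0$, modules $L_0,L_1,\dots$ as above, and $\Gamma$-modules $O_0=0,O_1,\dots$ such that*
$$\operatorname{Hom}_R(S_0,T_0(L_n))\cong U(L_{n+1})\oplus O_{n+1}$$
*as $\Gamma$-modules. The $O_n$ run through the scripts in order, separated by finite stretches of zeros.*

**Proof:** A *rule* assigns to $L$ the image of an idempotent matrix $p$ on $L^r$, with finitely many operators on it. Here $p$ and the operators are fixed matrices over the free algebra. Rules can be composed.

A space with any fixed number of operators, or *registers*, can be presented as a module $L$. Take one copy of the space for each register, let $x_1,x_2$ shift the copies, and let $x_3$ be diagonal. Each presentation is obtained from the other by a rule.

Our space has a basis $v_0,\dots,v_N$, and two registers hold the shifts, so $L$ is absolutely irreducible. The matrix units $e_{00}$ and $e_{NN}$ are polynomials in the shifts. So a rule can choose a line, and can lengthen the basis by one vector.

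The same rule can perform one step of a counter machine. A counter with value $i$ is the pair $e_{i0},e_{0i}$, and a bit is 0 or $e_{00}$. Counters are changed by the shifts and tested by multiplying by $e_{00}$. Adding $e_{i0}be_{0j}$, where $b$ is a bit, changes one entry of another register. Counter machines are universal (Minsky [1967]), so the machine can write any computable matrices into its registers.

It writes each script on a fresh interval of the basis, in blocks of a common length $d$, preceded by $d$ empty blocks. One register holds the projection $p_0$ onto the occupied coordinates, and others hold the action of $\Gamma$. Two more hold the map $s$ moving each block to the next, and its transpose.

A further register $z$, initially zero, is replaced by $szs^{T}$ at every step. When the writing is finished, the machine spends $d$ consecutive steps adding to $z$, at the $j$th step, the projection onto position $j$ of block $j$. Each of these positions is reached from the last by $s$ and one shift. Thereafter $z$ projects onto each block in turn. Let $O_n$ be the image of $p_0z$. The machine waits until the script has run before starting the next.

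Finally, reserve registers, never changed, to hold the $R\rtimes\Gamma$-module $S_0$. Then $U(L_{n+1})\oplus O_{n+1}$ is obtained from $L_n$ by a single rule which does not depend on $S_0$. Say it has idempotent $p$, and $\gamma$ acts by $m_\gamma$. Its value is the solution space of the equations
$$u_\gamma=pu_\gamma,\qquad u_{\delta\gamma}=m_\delta u_\gamma\qquad(\gamma,\delta\in\Gamma),$$
with $\Gamma$ permuting the unknowns $u_\gamma\in L^r$ by right translation. Introduce further unknowns for the products of words of bounded length with the coordinates of the $u_\gamma$. This gives an equivalent $\Gamma$-invariant system of degree at most one in $x_1,x_2,x_3$.

Let $P_1$ be the span of the unknowns, and let $P_2$ be $P_1^4$ modulo the equations. Maps $(P_1,P_2)\to(L,L)$ are exactly the solutions. This defines $S_0$, which we now write into the reserved registers of $L_0$. ∎

The next lemma will be used to find automorphisms one layer at a time.

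**Layer Lemma.** *Let $K'\le K$ be normal in a group $G$, with $G/K'=N\rtimes Q$ finite and $N$ a $kQ$-module. Suppose $K/K'=N_1\rtimes C$, where $N_1\le N$ and $C\le Q$ acts faithfully on $N$. Let $D$ be a perfect normal subgroup of $Q$ with $D\cap C=1$, $N^D=0$ and $N=N_1+[N,D]$. Suppose that a perfect normal subgroup $\mathcal D$ of $G$ centralizes $K'$ and maps onto $[N,D]D$.*

*Then any automorphism of $G$ which preserves $K$ and the image of $\mathcal D$ in $G/K$ preserves $K'$.*

*Suppose also that it is trivial on $G/K$ and that $H^1(Q,N_1)=0$. Then, up to conjugation by $N_1$, it is given on $G/K'$ by a* local symmetry: *an element $g\in GL(N)$, trivial on $N/N_1$, such that $(1,g)$ normalizes $Q\le Q/C\times GL(N)$. Such a $g$ commutes with $D$.*

**Proof:** Let $\mathcal N$ be a normal subgroup whose image in $G/K$ contains that of $D$. Then $[\mathcal N,\mathcal D]$ covers $D$, hence also $[N,D]=[[N,D],D]$. So it supplements the central subgroup $\mathcal D\cap K'$ in the perfect group $\mathcal D$, and $\mathcal D\le\mathcal N$. Thus $\mathcal D$ is the least normal subgroup with its image, and it is preserved.

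Because $N^D=0$, a $D$-endomorphism of $N$ is determined on $[N,D]$. It follows that $K'=C_K(\mathcal D)$, and that $N_1$ is the centralizer of $[N,D]$ in $K/K'$. So $K'$ is preserved. An automorphism trivial on $G/K$ also preserves $[N,D]$, $N_1$ and $N$. The cohomological hypothesis lets us assume that it preserves $Q$, and then it is determined by its action $g$ on $N$. It preserves $D=\mathcal DK'/K'\cap Q$ and is trivial on $Q/C$, so it fixes $D$ pointwise. ∎

I can now define the group. Let $J_1,\dots,J_{11}$ be the listed summands of $J$, on which $\Gamma_0$ acts affinely, and put
$$A_0=\operatorname{Sym}(9)\times\cdots\times\operatorname{Sym}(13)\times\Big(\prod_i Sp_{2i+4}(2)^{J_i}\Big)\rtimes\Gamma_0 .$$
The symplectic groups are complete, simple and distinct. So $A_0$ is complete, provided that $\Gamma_0$ is self-normalizing in $\prod\operatorname{Sym}(J_i)$. A normalizing element normalizes $J=O_2(\Gamma_0)$, so after a translation it is linear. It then normalizes each $GL(W_i)$ and preserves the isomorphism type of $W_i$, so it induces an inner automorphism of $\prod GL(W_i)$. Since the $J_i$ are absolutely irreducible, it lies in $\Gamma_0$.

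Let
$$G=G_0=U(L_0)\rtimes A_0,$$
where the program uses the scripts described next.

A *piece* of level $\ell$ is the iterated wreath product $S_4\wr C_2\wr\cdots\wr C_2$, with $\ell$ factors $C_2$. Its top has $\ell+1$ coordinates $\varepsilon_1,\varepsilon_2,\dots$. These are the product of the signs of the $S_4$ coordinates, followed by the signs of the actions on the blocks of each size.

Let $\Pi$ be a product of pieces and possibly one copy of $\operatorname{Alt}(4)$. Then $\operatorname{Aut}\Pi$ is its normalizer in $\operatorname{Aut}(O^2(\Pi))$, a group of the form $S_4\wr\operatorname{Sym}(r)$. Sylow 2-subgroups of symmetric groups are self-normalizing. So passing to $\operatorname{Aut}\Pi$ turns $\operatorname{Alt}(4)$ into $S_4$. If two pieces have the same level, it adds a *swap* $\sigma$ which merges them into one piece of the next level.

We shall see that if $O_m=\mathbb F_4$, with $C_3$ acting by scalars, then $G_{2m+2}$ acquires a new factor $S_4$. The resulting swaps appear in $G_{2m+3},G_{2m+5},\dots$, like the carries of a binary counter.

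Fix computable, strictly increasing numbers $a_n\ge n\dim\Lambda_n+2$. The $n$th script emits $\mathbb F_4$, separated each time by $a_n+2$ zeros, until $2^{a_n}$ copies have been emitted by all the scripts together. If the last copy is $O_m$, then $O_{m+a_n}$ is the trigger for $(\Lambda_n,H_n)$. The intervening outputs are zero, and three more zeros follow. Thus the swap which creates the piece of level $a_n$ appears at stage $e=2(m+a_n)+1$. Call this stage the $n$th *event*.

Put $U_n=U(L_n)\oplus O_n$.

**Finite Stage Lemma.** *For each $j<\omega$ we have $G_j=V_j\rtimes A_j$, where $V_0=U_0$ and the later $V_j$ have the following summands.*

| stage | summands of $V_j$ |
|---|---|
| $j=2n$ | $U_n$, $\ \mathfrak{sl}(W)\otimes U_n$, $\ X^*\otimes W$ |
| $j=2n+1$ | $\operatorname{Hom}(T,S)$, $\ X^*\otimes S$ |
| also, if $j=e$ | $T^*\otimes S'$, $\ X^*\otimes S'$ |
| also, if $j=e+1=2n$ | $U_n\otimes W^*\otimes M^\sigma$, $\ N_e$ |

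*Here $X$ is the top of $A_{j-1}$, together with $T'$ when $j=e$. The modules $M$ and $N_e$ are defined in the proof. The group $A_j$ acts trivially on $X$, except that a new swap acts on it, and $\tau$ acts on a summand $\mathbb F_4$ when $j=e+1$.*

*The group $A_j$ is built from $\Pi\times A_0$, where $\Pi$ is the current product of pieces. For each $i<j$ and each summand of $V_i$, one attaches a group $N\rtimes C$, called a* cell *of generation $i$. A cell first appears in $G_{i+1}$, and afterwards $C$ grows only as follows.*

1. *The cell of an engine acquires $\Gamma$ in $G_{i+2}$.*
2. *The cell of a trigger acquires $\tau$ in $G_{e+1}$ and $H$ in $G_{e+3}$.*
3. *If an element of order 3 acts on a summand through a factor $\mathbb F_4$, the cell acquires the conjugation of $\mathbb F_4$ in $G_{i+2}$.*
4. *The cell on $N_e$ grows in $G_{e+3}$ to the group $\mathcal C$ defined in the proof.*

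**Proof:** Induct on $j$. Let $D_j$ be the perfect residual of $A_j$. Once $V_j$ is known to be characteristic, $\operatorname{Aut}(G_j)$ is $Z^1(A_j,V_j)$ extended by the compatible pairs of automorphisms of $A_j$ and $V_j$. I first compute the contribution of each summand, and then the automorphisms of $A_j$. Because of the symmetric groups in $A_0$, the module $X$ always has at least five trivial summands.

*The ordinary summands.* The group $A_j$ acts on a summand $V$ through a retract $\bar A$. So
$$Z^1(A_j,V)=Z^1(\bar A,V)\oplus\operatorname{Hom}_{\bar A}(Y,V),$$
where $Y$ is the top of the kernel. By the inductive description, $Y$ is a sum of modules trivial for the perfect residual of $\bar A$, and of tops of modules $N$ of generation $j-1$. Each such top is a module over the algebra whose units form the group of its cell.

For an engine or a trigger, $\bar A=\Gamma$ and $Y$ is trivial. So the cocycles form $\bar U\oplus\operatorname{Hom}(A_j,U^\Gamma)$. The cell is $\bar U\rtimes E^\times$, and $H^1(A_j,\bar U)=0$. The summand $\mathbb F_4$ gives $\mathbb F_4\rtimes\mathbb F_4^\times=\operatorname{Alt}(4)$. Since $A_j$ acts on this group by inner automorphisms, it splits off as a direct factor and joins $\Pi$.

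For $V=\mathfrak{sl}(W)\otimes U_n$, put $N=Z^1(A_j,V)$ and $C=\operatorname{End}(U_n)^\times$. The module $Y$ has no composition factor $\mathfrak{sl}(W)$. So cocycles into $V$ or $N$ factor through $\Gamma\times GL(W)$. That group has trivial top, so $H^1(A_j,N)=0$.

For $X^*\otimes W$ and $X^*\otimes S$, again put $N=Z^1(A_j,V)$ and $C=\operatorname{Aut}_{A_j}(V)$. Do the same for $T^*\otimes S'$ and $U_n\otimes W^*\otimes M^\sigma$. For these last two, $N=V$ by the Matrix Lemma, since $Y$ involves no duals of natural modules. None of these summands has a top or a nonzero fixed vector.

It remains to consider $V=\operatorname{Hom}(T,S)$, on which $A_j$ acts through $GL_5(R)$. As a module for $GL_5(k)$ it is
$$(k\oplus\mathfrak{sl}_5)\otimes\operatorname{Hom}_k(T_0,S_0)\otimes W.$$
Its fixed vectors form $\operatorname{Hom}_R(T_0,S_0)\otimes W=W$. Its top is $\operatorname{Hom}_R(S_0,T_0)^*\otimes W=U_{n+1}^*\otimes W$. The fixed vectors map to zero in the top, because composites $S_0\to T_0\to S_0$ vanish. There are no maps from $\hat T$ to $V$. So the cocycles form $N\oplus\operatorname{Hom}(A_j,W)$, where $N=Z^1(GL_5(R),V)$.

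An endomorphism of $V$ or of $N$ acts on the $\mathfrak{sl}_5$-isotypic part as $1\otimes\psi$. Conjugation by $x_{12}(r)$ sends $e_{23}\otimes f$ to $e_{23}\otimes f+e_{13}\otimes rf$. Hence $\psi$ commutes with $R$ on the left, and likewise on the right, so $\psi\in\operatorname{End}(W)$. If $\psi=0$, the image of the endomorphism is fixed by $GL_5(k)$, and so by its normal closure $GL_5(R)$. Thus $C=GL(W)$, and $\operatorname{End}_{D_j}(N)=\operatorname{End}(W)$.

*The event.* Let $j=e$, and let $a=a_n$. Then $X=k[\sigma]^a\oplus k^m$. The summand $V=X^*\otimes S'$ has endomorphism ring $\mathcal E=\operatorname{End}_\sigma(X^*)\otimes\Delta^+$. The group $\mathcal E^\times$ is perfect by the Matrix Lemma. Put $M=X^*\otimes\Delta$, so that the fixed vectors of $V$ form $M^\sigma$.

Here $\bar A=E'^\times\times\langle\sigma\rangle$. The only part of $Y$ that can map to $V$ is $X'\oplus\mathbb F_4$. In this sum $X'=k[\sigma]^a\oplus k^{m'}$ with $m'\ge5$, and $\mathbb F_4$ is the component of $\hat T'$ at $q_1$. Since $H^1(E'^\times,S')=0$,
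$$N_e:=Z^1(A_e,V)=N^0\oplus\operatorname{Hom}_\sigma(X',M)\oplus\operatorname{Hom}(\mathbb F_4,M^\sigma).$$
The module $N^0$ is the sum of the coboundaries and of $Z^1(\langle\sigma\rangle,M)=M^\sigma$. The $D_e$-fixed part of $N_e$ is $\operatorname{Hom}_\sigma(k\oplus X'\oplus\mathbb F_4,M)$, and the quotient by it is $X^*\otimes(S'/\Delta)$.

I count this quotient, with the group $\mathcal E^\times$, as a cell of generation $e$. I count the fixed part in generation $e+1$. The whole of $N_e$ is listed in $V_{e+1}$, with $\mathcal E^\times\le A_{e+1}$. By the Matrix Lemma, $N_e$ has no top, fixed vectors or first cohomology for $A_{e+1}$, and neither has its $D_e$-fixed part.

Let $g$ be an automorphism of $N_e$ which commutes with $D_e$ and $\mathcal E$ and is trivial on the quotient. Then $g-1$ kills the coboundaries. What is left of $N^0$ is $M^\sigma/(\sigma-1)M$. This has no nonzero $\mathcal E$-map to $M$, because every nonzero submodule of $M$ meets $(\sigma-1)M$. So $g$ fixes $N^0$.

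By Yoneda's lemma, the $\mathcal E$-maps between the modules $\operatorname{Hom}_\sigma(Z,M)$ come from the $\sigma$- and $\Delta$-linear maps between the modules $Z\otimes\Delta$. The element $\tau$ acts on the last summand of $N_e$ through $\mathbb F_4$. So the maps $g$ which commute with $\tau$ form $\mathcal C\times(\mathbb F_4\otimes\Delta)^\times$, where
$$\mathcal C=(X'^\sigma\otimes\Delta)\rtimes\operatorname{Aut}_{\sigma,\Delta}(X'\otimes\Delta).$$
An element $t$ of the first factor sends $f\in\operatorname{Hom}_\sigma(X',M)$ to $f+f(t)$, with $f(t)\in M^\sigma\subseteq N^0$.

Conjugation by an element $y$ in the kernel of the action on $V$ sends a cocycle $f$ to $f$ plus the coboundary of $f(y)$. Therefore
$$y\text{ acts on }N_e\text{ as the element }(\sigma-1)y\otimes1\text{ of }\mathcal C.\tag{3}$$
The swap acts as $\sigma\in\operatorname{Aut}(X')$, multiplied by the central involution of $\mathcal E^\times$.

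So the group attached in $G_{e+2}$ is $\mathcal C_0\times(\mathbb F_4\otimes\Delta)^\times$, where $\mathcal C_0$ is the kernel of the action
$$\mathcal C\to GL_a(\Delta)\quad\text{on}\quad(\sigma-1)X'\otimes\Delta=\Delta^a.$$
The group $\mathcal C_0$ is perfect. Indeed, it is generated by the perfect group $GL_{m'}(\Delta)$ and by elementary transformations which that group moves without fixed points.

*The next module.* Apart from maps from a top to the fixed vectors, there are no $A_j$-maps between distinct summands of $V_j$. Likewise there are no $D_j$-maps between distinct modules $N$ of one generation. Both facts follow by comparing the composition factors for $GL(W)$ or for $GL_5(k)\le B^\times$, and from the remark above on last maps.

The cocycles and endomorphisms omitted from the cells make up the group of homomorphisms from the top of $G_j$ to its center. This group is $V_{j+1}$, except that at an event $\operatorname{Hom}(A_e,M^\sigma)$ has been left inside $N_e$. The cocycles in each $N$ take values in $[V,A_j]$, so they act trivially on the top of $G_j$. Since
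$$\operatorname{Hom}(U_{n+1}^*\otimes W,W)=U_{n+1}\oplus(\mathfrak{sl}(W)\otimes U_{n+1}),$$
we obtain the summands in the table.

*Local symmetries.* Let $K_i$ be the normal subgroup of $G_j$ made of the generations from $i$ onwards, so that $G_j/K_0=\Pi\times A_0$. The Layer Lemma applies to $K_i\ge K_{i+1}$ for $i<j$, with $D=D_i$ and with $\mathcal D$ the perfect residual of the image of $G_i$. This $\mathcal D$ centralizes the later generations. It centralizes the later central automorphisms because it consists of inner automorphisms, and the later cocycles vanish on it because it is perfect. It is normalized by all the enlargements (1)–(4) in the statement. We have $N_1=N$ except in generation $e+1$.

The condition $H^1(Q,N_1)=0$ has been checked for $N_e$. For the other modules, $H^1(Q,N)$ embeds in $H^1(D,N)^Q$. For $\bar U$ and for $\mathfrak{sl}(W)\otimes U_n$, this vanishes because $H^1(A_i,N)=0$. In the remaining cases $C$ is the unit group of an algebra which is spanned by its units and has no quotient $k$. So $C$ fixes no nonzero vector of $H^1(D,N)$.

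The subgroup $K_0$ is characteristic. The socle of $A_0$ is normal in $G_j$ and is recognized by its composition factors, all other nonabelian factors being linear groups of degree at least five. An element which is trivial in $\Pi$ and centralizes the perfect residual $G_j^\infty$ lies in each $K_i$, and so in the 2-group $K_j$. Therefore $O^2(\Pi)=O^2(C_{G_j}(G_j^\infty))$. Finally, $K_0$ is the centralizer of these two subgroups. The same reasoning shows that the center of $G_j$ is $V_j^{A_j}$.

The local symmetries of the cells are as follows.

For an engine or a trigger they are given by (2). The normalizer of $B^\times$ is $B^\times\Gamma$, which is self-normalizing. The successive normalizers of $E'^\times$ are $B'^\times$ and $B'^\times H$, and the latter is self-normalizing.

For the other cells except $N_e$, a local symmetry is a $D$-endomorphism of $N$. So it lies in $C$, unless a swap or an element of order 3 acts through $X$ or through $O_n=\mathbb F_4$. A swap acts as the unique central involution of $C$, because the relevant endomorphism ring has center $k[\sigma]$. So a local symmetry commutes with it and again lies in $C$.

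An element of order 3 acts as a generator of the unique central subgroup of order 3 in $C$. So a local symmetry lies in $C$ after multiplication by the conjugation of $\mathbb F_4$. That conjugation is itself a local symmetry, since the summand involving $\mathbb F_4$ has no first cohomology.

The same argument applies to $N_e$ in $G_{e+2}$, because $\Lambda$ is connected. It shows that the local symmetries are generated by $\mathcal C\times(\mathbb F_4\otimes\Delta)^\times$ and the conjugation of $\mathbb F_4$. All of these occur. Indeed, $\mathcal C_0$ is normal in $\mathcal C$, and by (3) the pieces act through $\mathcal C_0$ and the center of $\mathcal E^\times$.

*Which symmetries extend.* Suppose that $\sigma$ or $\tau$ acts on a summand through $X$. In the next group that action lies in the center of $C$. We can then cancel it by changing the lift of $\sigma$ or $\tau$, after which the cell no longer distinguishes that element.

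In particular, a merged piece is a direct factor one stage after its swap appears. At an event, (3) shows that it is a direct factor two stages after. In the stage at which the swap appears, the piece cannot be exchanged with another of the same level, since only one of the two acts nontrivially on $V_j$. This gives the timing stated before the lemma.

The group $\Gamma$ extends at once, because $T$ and $S$ are $\Gamma$-equivariant. Likewise $\tau$ extends at once, because $S'$ is a $B'$-module. The conjugations of $\mathbb F_4$ and the group $\mathcal C$ extend trivially to the later generations.

The group $H$ first normalizes the trigger's cell in $G_{e+1}$. It acts on $S'$, and hence on the cells of generation $e$. But no $h\ne1$ extends to $V_{e+1}$. The action of $B'^\times$ on $X^*\otimes W$ is through its component at $q_1$, and $h$ moves that vertex.

In $G_{e+2}$ the actions of $\tau$ on $X^*\otimes W$ and on $\operatorname{Hom}(\mathbb F_4,M^\sigma)$ can be cancelled. Then $H$ extends. It acts through $S'$ and $\Lambda$ on $T^*\otimes S'$, on $N_e$, on $U_n\otimes W^*\otimes M^\sigma$ and on their groups. It acts trivially on the other later cells.

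Every symmetry listed extends at least to $G_j/K_j$ and preserves each $D_i$. By the Layer Lemma the subgroups $K_i$ are therefore characteristic, and so is $V_j$. We have found all the automorphisms of $G_j$.

*The action on $X$.* It remains to check that no new symmetry other than a swap or $\tau$ moves the top of $A_j$. The group $\Gamma$ moves only $B^\times$ and $\bar U$, and these contribute nothing to the top. A conjugation of $\mathbb F_4$ alters the group only by elements of $O^2$. The group $\mathcal C$ alters it only by elements of the perfect subgroup $N_e\mathcal C_0$.

The modules moved by $H$ have no coinvariants. The groups it moves are
$$B'^\times,\quad\mathcal E^\times,\quad(\Delta^+)^\times,\quad\mathcal C_0,\quad(\mathbb F_4\otimes\Delta)^\times,\quad(\operatorname{End}(U_n)\otimes\Delta^{\rm op})^\times.$$
The first five have trivial top. The group $H$ acts trivially on the top of the last by the Matrix Lemma, since it fixes the stratifying idempotents. This completes the induction. ∎

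**Proof of the Main Theorem:** Call a stage $m$ *quiet* if it is the last even stage of one of the scripts. Then $G_m=\Pi_m\times G'_m$, where $\Pi_m$ is a single piece and $G_m'$ is its centralizer.

For fixed $j$, the quotient $\Omega_j=G'_m/K_j$ is independent of $m$ when $m$ is large and quiet. It has no further local symmetries, so it is complete by the Layer Lemma. Let $\Omega=\varprojlim\Omega_j$ and $\Pi_\omega=\bigcup\Pi_m$.

*The group $G_\omega$.* The maps of the tower embed each $A_j$ in the next stage and send $V_j$ onto the coboundaries. So $G_\omega$ embeds in $\Pi_\omega\times\Omega$. The kernel of its projection onto $\Pi_\omega$ is the limit $\Omega_{\rm fin}$ of the groups $G'_m$, which is dense in $\Omega$.

An element of $G'_m$ acts trivially on all generations after $m+1$. At events this follows from (3), since its image in $X'$ is fixed by $\sigma$. So each element of $\Omega_{\rm fin}$ centralizes an open subgroup of $\Omega$. Consequently $\Omega_{\rm fin}$ is a union of finite normal subgroups of $\Omega$.

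For the $n$th event, let
$$\mathcal Y_n=(\sigma-1)M\times\Delta_n^{a_n}\le N_e\rtimes\mathcal C_0,$$
where $\Delta_n=M_5(\Lambda_n)$. This is a finite normal subgroup of $\Omega$. Let $e_{n,i}$ be the basis vectors of its second factor. By (3), the image in $\Omega$ of an element $y\in\Pi_m$ is the infinite product
$$\prod_n\ \sum_i\varepsilon_i(y)\,e_{n,i},\tag{4}$$
taken over the events after $m$.

The groups attached at the $n$th event move every nontrivial element of $\mathcal Y_n$. So an element of $\prod\mathcal Y_n$ lies in $\Omega_{\rm fin}$ only if almost all its components are trivial. Let $\Phi_0$ be the image of $G_\omega$ in $\Omega$. It follows that $G_\omega$ is the fiber product of $\Pi_\omega$ and $\Phi_0$ over the common quotient
$$\Phi_0/\Omega_{\rm fin}\cong\bigoplus_{i<\omega}k,$$
whose coordinates are the $\varepsilon_i$. In particular $G_\omega$ is centerless.

*The two factors.* An automorphism of $\Pi_\omega$ is determined by its action on $O^2(\Pi_\omega)$, a direct sum of copies of $\operatorname{Alt}(4)$. It permutes these copies and preserves their nested partitions into blocks. Hence it preserves each $\varepsilon_i$.

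The group $\Pi^*=\operatorname{Aut}(\Pi_\omega)$ has a unique minimal normal subgroup, the direct sum of the Klein four-groups. The elements having finite commutator with that subgroup form $\Pi_\omega$. So $\Pi_\omega$ is characteristic in $\Pi^*$, which is therefore complete. Neither group has a nontrivial finite normal subgroup.

Suppose next that $\Omega_{\rm fin}\le\Phi\le\Omega$. The Layer Lemma applies to $\Phi$ just as it did at the finite stages. It shows inductively that any automorphism of $\Phi$ preserves the kernel of $\Phi\to\Omega_j$ for every $j$. The automorphisms induced on the complete groups $\Omega_j$ are inner and compatible. Therefore
$$\operatorname{Aut}(\Phi)=N_\Omega(\Phi).$$

In $G_\omega$, the subgroup $\Omega_{\rm fin}$ is the join of the finite normal subgroups. The kernel of the projection to $\Omega$ is its centralizer. So both are characteristic. Since $\Pi^*$ fixes each $\varepsilon_i$, we get $G_{\omega+1}=\Pi^*\times\Phi_1$, where $\Phi_1$ is the centralizer in $\Omega$ of $\Phi_0/\Omega_{\rm fin}$. By (4),
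$$\Phi_1=\{g\in\Omega:\text{ for each }i,\ g\text{ fixes }e_{n,i}\text{ for almost all }n\}.$$

In any product $\Pi^*\times\Phi$ with $\Phi$ as above, $\Pi^*$ is the centralizer of the finite normal subgroups, and $\Phi$ is the centralizer of $\Pi^*$. So both factors are characteristic. By induction,
$$G_{\omega+\alpha}=\Pi^*\times\Phi_\alpha\qquad(\alpha\ge1),$$
where the $\Phi_\alpha$ form the normalizer tower of $\Phi_1$ in $\Omega$.

*The normalizer tower.* The group induced by $\Omega$ on $\mathcal Y_n$ is $F_n\rtimes Q_n$. Here $F_n=\operatorname{Hom}_{\Delta_n}(\Delta_n^{a_n},(\sigma-1)M)$ comes from the cocycles, and $Q_n$ preserves both factors of $\mathcal Y_n$. On the second factor, $Q_n$ induces the whole of $GL_{5a_n}(\Lambda_n)\rtimes H_n$. The kernel of that action contains $GL_5(k)\le\mathcal E^\times$. So it contains an element $c_n$ of order 31 for which $c_n-1$ is invertible on $(\sigma-1)M$.

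These actions are independent for different $n$. Hence $\Omega$ maps onto the reduced product $\mathbf F\rtimes\mathbf Q$, and the kernel lies in $\Phi_1$. The image of $\Phi_1$ is $\mathbf F_0\rtimes\mathbf Q_1$. Here $\mathbf F_0$ consists of the maps killing every constant basis vector, and $\mathbf Q_1$ is the preimage of the initial group of the Tower Lemma, with $r_n=5a_n$.

Let $\mathbf Q_\alpha$ be the normalizer tower of $\mathbf Q_1$ in $\mathbf Q$. By the Tower Lemma it has height $\omega_1$. Its groups preserve $\mathcal M$, and so they preserve $\mathbf F_0$. If $f\in\mathbf F$ normalizes $\mathbf F_0\rtimes\mathbf Q_\alpha$, then $(\mathbf c-1)f\in\mathbf F_0$, and so $f\in\mathbf F_0$. By induction, the image of $\Phi_\alpha$ is $\mathbf F_0\rtimes\mathbf Q_\alpha$ for every $\alpha\ge1$.

The tower of $G$ therefore grows at every countable stage and is complete at $\omega+\omega_1=\omega_1$. ∎

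The group $G_\omega$ is infinite, so the same example also answers Hamkins's question whether that can happen for a finite group. It is a countable, locally finite, centerless group of height $\omega_1$.

The group $G$ is produced by a finite computation and the proof takes place in ZFC. So the same group has height $\omega_1$ in every forcing extension. By collapsing cardinals, its height can be made larger than any given ordinal. No ordinal bound on the heights of finite groups can therefore survive all forcing.

Several questions remain. Is there a finite group whose tower is taller than $\omega_1$? Can the tower of a finite group still have a center at stage $\omega+1$? Is there a finite solvable group with an uncountable tower?
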